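\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rounddown}[1]{\left\lfloor#1\right\rfloor}
\DeclareMathOperator{\cl}{cl}

\title{Partitions into Rainbow Bases and Simultaneous Matroid Equitability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a matroid whose ground set is the disjoint union of $k$ bases, and divide its elements into any number of classes. We prove that if every class has at most $k-4$ elements, then $M$ can be partitioned into $k$ bases, none of which contains two elements of the same class. If $k$ is prime, classes of size $k-1$ are allowed, which is best possible. This proves a conjecture of H\"orsch, Kaiser, and Kriesell for every prime $k$, and up to an additive $3$ for every $k$. It also proves their conjecture on classes of size two in full. The prime case rests on an equivariant degree argument. The general case follows by repeatedly repartitioning a prime number of the bases.

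It follows that Rota's basis conjecture holds in every matroid if four more bases are supplied: any $n+4$ bases of a rank-$n$ matroid can be rearranged into $n+4$ rainbow bases. In Rota's original $n\times n$ array, the rows can be permuted so that every column has rank at least $n-4$, and at least $n-1$ if $n$ is prime. We also obtain a one-sided equitability theorem for arbitrarily many weight functions with disjoint supports, and exact cases of the Aharoni--Berger conjecture on coloring the intersection of two matroids.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that a matroid can be partitioned into $k$ bases. How many sets can one such partition spread evenly at the same time? Akrami, Liu, Raj, and V\'egh~\cite{ALRV} showed that a single set can always be divided as evenly as its size permits. B\'erczi, Liu, Reis, and Tarnawski~\cite{BLRT} extended this to a single weight function. They asked whether many weight functions can be balanced together, with an error that depends only on how many of them are nonzero at any one element. The first case is that of disjoint supports, where the error should not depend on the number of functions at all.

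The basic instance of this question is a well-known problem in its own right. Divide the ground set into \emph{classes}, and call a set \emph{rainbow} if it has at most one element in each class. If the classes have at most $k$ elements, then an even division is a partition into $k$ rainbow bases. Such a partition need not exist. For example, $K_4$ is the union of two spanning trees, but not of two that are rainbow with respect to its three perfect matchings. For classes of size $k$, deciding existence is NP-hard for each $k\ge2$, already in graphic matroids~\cite{HKK}. H\"orsch, Kaiser, and Kriesell~\cite{HKK} conjectured that one unit of slack removes every obstruction.

\begin{conjecture}[H\"orsch, Kaiser, Kriesell]\label{conj:HKK}
If a matroid can be partitioned into $k$ bases and every class has at most $k-1$ elements, then it can be partitioned into $k$ rainbow bases.
\end{conjecture}

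They stated the case of classes of size at most two, with $k\ge3$, as a separate conjecture. In that case they obtained a cover by about $5k/2$ rainbow bases, and by $13$ when $k=3$. Our main result is the following.

\begin{theorem}[Partition into rainbow bases]\label{thm:main}
Let $M$ be a matroid whose ground set $E$ can be partitioned into $k$ independent sets, and let $E$ be divided into classes of size at most $\ell$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item there is a prime $p$ with $\ell<p\le k$, or
\item $\ell\le k-4$.
\end{enumerate}
Then $E$ can be partitioned into $k$ rainbow independent sets. If $E$ is the disjoint union of $k$ bases, then all of these sets are bases.
\end{theorem}

The last assertion follows by counting elements. It depends on the fact that no additional part is used. Part~(a) proves Conjecture~\ref{conj:HKK} for prime $k$. With $p=3$, it proves the conjecture on classes of size two for all $k\ge3$. Part~(b) is within $3$ of the conjectured bound for every $k$, regardless of the rank and of the number of classes.

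The proof begins with the case in which $k=p$ is prime. We regard a partition as a coloring by $\Z_p$ and record, for each partial rainbow coloring, the $p$ flats spanned by its colors. If no complete coloring has independent color sets, then these records form a poset of small height. Because $M$ is a union of $p$ independent sets, we can arrange that shifting the colors fixes no record. A degree argument shows that these two properties are incompatible.

The same argument lets us require that the colors used on a class come in consecutive pairs, and this is what allows us to leave the primes. For general $k$, we alternately repartition two overlapping groups of $p$ parts. The pairing condition forces about half of the colors missed by a class to lie in the next group. As a result, the imbalance of every class is halved in every two steps.

Our first application concerns Rota's basis conjecture~\cite{HR}. It asserts that if the rows of an $n\times n$ array are bases of a rank-$n$ matroid, then each row can be permuted so that all columns are bases. Here repeated elements are treated as parallel copies, and the given bases are the classes.

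\begin{theorem}\label{thm:rota}
Let $M$ be a matroid of rank $n$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Any $k\ge n+4$ bases of $M$ can be rearranged into $k$ rainbow bases. If $n+1$ is prime, this holds for all $k\ge n+1$.
\item If the rows of an $n\times n$ array are bases of $M$, then each row can be permuted so that every column has rank at least $n-4$. If $n$ is prime, rank at least $n-1$ can be attained.
\item Rota's conjecture holds for any $n$ bases that have four elements in common. If $n$ is prime, one common element suffices.
\end{enumerate}
\end{theorem}

Our second application returns to equitability. For $k\ge2$, let $\ell(k)\coloneqq\max\{k-4,p-1\}$, where $p$ is the largest prime not exceeding $k$.

\begin{theorem}[Simultaneous equitability]\label{thm:equitable}
Let $M$ be a matroid whose ground set $E$ can be partitioned into $k\ge2$ bases. Let $w_1,\dots,w_m\in\R_{\ge0}^E$ have pairwise disjoint supports, and let $\mu_i\coloneqq\max_{e\in E}w_i(e)$. Then there is a partition into bases $E=B_1\sqcup\dots\sqcup B_k$ such that
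\begin{equation}\label{eq:equitable}
 w_i(B_j)\le\frac{w_i(E)}{\ell(k)}+\left(1-\frac1{\ell(k)}\right)\mu_i
 \qquad\forall i\in[m],\ j\in[k].
\end{equation}
In particular, $w_i(B_j)\le w_i(E)/k+5\mu_i$ whenever $w_i(E)/k\le\ell(k)\mu_i$.
\end{theorem}

For $m=1$, the upper bound in~\cite{BLRT} is \eqref{eq:equitable} with $k$ in place of $\ell(k)$. Passing from one function to arbitrarily many thus costs at most $4$ in the denominator. This is only a partial answer to the question of~\cite{BLRT}, which also asks for lower bounds, for an additive error at every average load, and for overlapping supports.

Finally, we consider two matroids on a common ground set. Let $\chi(M)$ be the least number of independent sets covering the ground set, and define $\chi(M\cap N)$ in the same way using common independent sets. Conjecture~\ref{conj:HKK} is a special case of the following conjecture~\cite{AB,ABZ}.

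\begin{conjecture}[Aharoni, Berger]\label{conj:AB}
If $\chi(N)\le\chi(M)$, then $\chi(M\cap N)\le\max\{\chi(M),\chi(N)+1\}$.
\end{conjecture}

When $N$ is a partition matroid, we prove this bound whenever $\chi(N)+1$ is prime, and we prove it in all cases with $4$ in place of $1$. For arbitrary $N$, we show that $\chi(M\cap N)=\chi(M)$ whenever there is a prime between $2\chi(N)$ and $\chi(M)$.

\subsection{Further related work}

We describe the closest earlier results and the origins of the tools that we use.

\paragraph{Coloring two matroids.}
Davies and McDiarmid~\cite{DM} proved that $\chi(M\cap N)=\max\{\chi(M),\chi(N)\}$ when both matroids are strongly base-orderable. In general, computing $\chi(M\cap N)$ is intractable~\cite{BS}. Aharoni and Berger~\cite{AB} bounded it by $2\max\{\chi(M),\chi(N)\}$, and Berger and Guo~\cite{BG} improved the bound to $\chi(M)+\chi(N)$. Arndt, Moseley, Pruhs, Swamy, and Zlatin~\cite{AMPSZ} gave an algorithm that uses $(1+\varepsilon)\max\{\chi(M),\chi(N)\}$ colors, provided that this maximum is at least a constant times $\varepsilon^{-5}\log|E|$. These general bounds use more than $\chi(M)$ sets, so they do not give partitions into bases.

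\paragraph{Rota's basis conjecture.}
The results of Drisko~\cite{Drisko} and Glynn~\cite{Glynn} imply the conjecture for real vector spaces whose dimension differs by one from an odd prime. A recent preprint~\cite{charp} treats vector spaces of dimension and characteristic $p$, and also gives rainbow partitions of vectors with a bound in terms of the next prime. For arbitrary matroids, Buci\'c, Kwan, Pokrovskiy, and Sudakov~\cite{BKPS} found $(1/2-o(1))n$ disjoint rainbow bases. Pokrovskiy~\cite{Pok} found $n-o(n)$ disjoint rainbow independent sets of size $n-o(n)$. Our proof of Theorem~\ref{thm:rota}(ii) gives $n$ such sets of size $n-4$. Montgomery and Sauermann~\cite{MS} obtained $(1-o(1))n$ disjoint rainbow bases and a cover by $(1+o(1))n$ of them. We do not improve their packing bound.

\paragraph{Topological methods.}
The lattice of flats already appears in the topological arguments of~\cite{AB}. Our Lemma~\ref{lem:degree} adapts the degree argument for the optimal colored Tverberg theorem, due to Blagojevi\'c, Matschke, and Ziegler~\cite{BMZ} and to Vre\'cica and \v{Z}ivaljevi\'c~\cite{VZ}; see also Dold~\cite{Dold}. Their chessboard complexes correspond to classes of size exactly $p-1$. Karasev and Petrov~\cite{KP} used a related argument to find disjoint pairs in $\Z_p$ with prescribed differences. Tverberg-type theorems for matroids were proved by B\'ar\'any, Kalai, and Meshulam~\cite{BKM} and by Pat\'ak~\cite{Patak}. They produce sets whose images or closures intersect, rather than a partition into independent sets.

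\subsection{Notation and preliminaries}
\label{sec:prelim}

We write $[k]\coloneqq\{1,\dots,k\}$. All matroids are finite. The rank function and the closure operator are denoted by $r$ and $\cl$. Restriction, contraction, direct sum, and duality are denoted by $M|_X$, $M/X$, $M\oplus N$, and $M^*$. Adding a \emph{coloop} means taking the direct sum with a one-element matroid of rank one.

A \emph{coloring} of $E$ is a map from $E$ to a set of colors. It is \emph{proper} if the elements of each color form an independent set. The word \emph{class} always refers to the prescribed division of $E$, never to the elements of one color. A matroid is \emph{$k$-colorable} if it has a proper coloring with $k$ colors. By a theorem of Edmonds~\cite{Edmonds}, this holds if and only if
\begin{equation}\label{eq:edmonds}
 |X|\le k\cdot r(X)\qquad\forall X\subseteq E.
\end{equation}
Adding coloops preserves $k$-colorability.

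Let $p$ be an odd prime. We call a subset of $\Z_p$ \emph{paired} if it is a disjoint union of sets of the form $\{c,c+1\}$. For even $t$ with $2\le t\le p-1$, let $S_t$ be the simplicial complex whose facets are the paired sets of size $t$. By Gale's evenness condition \cite[Theorem~0.7]{Ziegler}, $S_t$ is the boundary complex of the $t$-dimensional cyclic polytope with $p$ vertices. It is therefore a triangulated $(t-1)$-sphere, and it is invariant under the shift $c\mapsto c+1$.

We also use a theorem of Nagura~\cite{Nagura}: for every integer $x\ge25$, there is a prime $p$ with $x<p<6x/5$.

\paragraph{Organization.}
Section~\ref{sec:prime} treats a prime number of parts and proves Theorem~\ref{thm:main}(a). Section~\ref{sec:general} proves Theorem~\ref{thm:main}(b). Section~\ref{sec:applications} contains the applications to Rota's conjecture, to equitability, and to pairs of matroids.

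\section{A prime number of bases}
\label{sec:prime}

We derive Theorem~\ref{thm:main}(a) from a stronger statement, which also restricts the set of colors used on each class.

\begin{theorem}\label{thm:paired}
Let $p$ be an odd prime and let $M$ be a $p$-colorable matroid on $E=E_1\sqcup\dots\sqcup E_m$, where each $|E_i|$ is even and at most $p-1$. Then there is a proper coloring $\sigma\colon E\to\Z_p$ such that, for every $i\in[m]$, the map $\sigma$ is injective on $E_i$ and $\sigma(E_i)$ is paired.
\end{theorem}

We may assume that $E$ and all the $E_i$ are nonempty. Put $n_i\coloneqq|E_i|$ and $n\coloneqq|E|$. We identify a partial coloring of $E$ with its graph, which is a subset of $E\times\Z_p$. Let $K$ be the simplicial complex of all partial colorings whose restriction to each $E_i$ is injective and has a face of $S_{n_i}$ as its image. The facets of $K$ are the colorings of all of $E$ that are injective with paired image on each class. We must show that one of them is proper.

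The group $G=\Z_p$ acts on $K$ by adding a constant to all colors. It acts freely on the nonempty faces, since a partial coloring gives an element at most one color. The following lemma does not involve the matroid.

\begin{lemma}\label{lem:degree}
Let $Q$ be a finite poset on which $G$ acts freely by order automorphisms. If there is an order-preserving $G$-equivariant map $\lambda$ from the nonempty faces of $K$ to $Q$, then $Q$ has a chain of $n$ elements.
\end{lemma}

\begin{proof}
We use augmented simplicial chain complexes $C_*(\cdot)$ with coefficients in $\F_p$. Let
\[
 S\coloneqq S_{n_1}*\dots*S_{n_m}
\]
be the join, with vertex set $[m]\times\Z_p$. It is a triangulated $(n-1)$-sphere. Hence every cycle in $C_j(S)$ with $j\le n-2$ is a boundary, and the cycles in $C_{n-1}(S)$ are the multiples of the fundamental cycle $[S]$. The group $G$ acts on $S$. It fixes $[S]$, because $\F_p^\times$ has no element of order $p$.

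Let $\pi\colon K\to S$ send the vertex $(e,c)$ with $e\in E_i$ to $(i,c)$. This is an equivariant simplicial map that is injective on every face. We also write $\pi$ for the induced chain map. Orient each facet of $K$ so that its image has the orientation that it has in $[S]$, and let $z\in C_{n-1}(K)$ be the sum of these oriented facets. Since $[S]$ is $G$-invariant, so is $z$.

We claim that $\partial z=0$. A face $\rho$ of $K$ with $n-1$ vertices leaves exactly one element $e\in E_i$ uncolored. Its image $\pi(\rho)$ lies in exactly two facets of $S$, obtained by adding vertices $(i,c)$ and $(i,c')$. Thus $\rho$ lies in exactly two facets of $K$, obtained by giving $e$ the color $c$ or $c'$. Their contributions at $\rho$ cancel, because the contributions of their images cancel in $\partial[S]$. This proves the claim. Every facet of $S$ is the image of exactly $\prod_i n_i!$ facets of $K$. As $n_i<p$ for all $i$, we get
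\begin{equation}\label{eq:degree}
 \pi(z)=\Big(\prod_{i=1}^m n_i!\Big)[S]\ne0.
\end{equation}

Suppose that every chain of $Q$ has at most $n-1$ elements. Then the order complex $L$ of $Q$ has dimension at most $n-2$. The action of $G$ on the nonempty faces of $L$ is free, since an order automorphism that maps a finite chain to itself fixes each of its elements. Consequently, for $j\ge0$, both $C_j(L)$ and $C_j(K)$ have bases that are permuted freely by $G$. An equivariant linear map on either space can therefore be prescribed arbitrarily on one basis element from each orbit.

We construct an equivariant chain map $g\colon C_*(L)\to C_*(S)$, starting with the identity in degree $-1$. Given $g$ in degrees below $j$, where $0\le j\le n-2$, take an orbit representative $\tau$ in degree $j$. The chain $g(\partial\tau)$ is a cycle of degree $j-1$, so we can choose $g(\tau)$ with $\partial g(\tau)=g(\partial\tau)$.

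The map $\lambda$ is a simplicial map from the barycentric subdivision of $K$ to $L$. Composing the subdivision chain map, the chain map of $\lambda$, and $g$, we obtain an equivariant chain map $f\colon C_*(K)\to C_*(S)$. It is the identity in degree $-1$. It is zero in degree $n-1$, since $C_{n-1}(L)=0$.

In the same way, we construct equivariant maps $h_j\colon C_j(K)\to C_{j+1}(S)$ with $h_{-1}=0$ and
\begin{equation}\label{eq:homotopy}
 \pi-f=\partial h_j+h_{j-1}\partial\quad\text{on }C_j(K),\qquad 0\le j\le n-2.
\end{equation}
Indeed, for an orbit representative $\tau$ in degree $j$, the chain $(\pi-f-h_{j-1}\partial)(\tau)$ is a cycle by induction. Its degree is at most $n-2$, so it is the boundary of a chain that we take to be $h_j(\tau)$.

Now consider $\varphi\coloneqq\pi-f-h_{n-2}\partial$ on $C_{n-1}(K)$. By \eqref{eq:homotopy}, $\partial\varphi=0$. Thus $\varphi$ is an equivariant map into the multiples of $[S]$, on which $G$ acts trivially. The invariant chain $z$ is the sum of the $p$ translates of a chain $z_0$, formed by taking one oriented facet from each orbit. It follows that $\varphi(z)=p\,\varphi(z_0)=0$. On the other hand, $f(z)=0$ and $\partial z=0$ give $\varphi(z)=\pi(z)$. This contradicts \eqref{eq:degree}.
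\end{proof}

We next build the poset from the flats of $M$. The sets that satisfy \eqref{eq:edmonds} with equality need some care, because all $p$ colors may span such a set.

\begin{proof}[Proof of Theorem~\ref{thm:paired}]
We first reduce to the case in which $M$ is a direct sum of matroids whose ground sets $C$, called \emph{pieces}, satisfy
\begin{equation}\label{eq:pieces}
 |C|\le p\cdot r(C)\qquad\text{and}\qquad |X|<p\cdot r(X)\quad\forall\,\emptyset\ne X\subsetneq C.
\end{equation}
Start with the single summand $M$. If a summand $N$ has a nonempty proper subset $X$ with $|X|=p\cdot r_N(X)$, replace it by $N|_X$ and $N/X$. Both satisfy \eqref{eq:edmonds} with $k=p$. This is clear for the restriction, and for $Y$ disjoint from $X$ we have
\[
 |Y|=|X\cup Y|-|X|\le p\big(r_N(X\cup Y)-r_N(X)\big)=p\cdot r_{N/X}(Y).
\]
Every independent set of $N|_X\oplus N/X$ is independent in $N$, so a proper coloring of the new matroid is proper for the old one. The number of summands grows, and the process ends with \eqref{eq:pieces}. From now on, $M$ denotes the resulting direct sum. It has no loops.

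For a nonempty face $\sigma$ of $K$, define
\[
 F_c(\sigma)\coloneqq\cl\big(\sigma^{-1}(c)\big)\quad(c\in\Z_p),
 \qquad
 H(\sigma)\coloneqq\sum_{c\in\Z_p}r\big(F_c(\sigma)\big).
\]
Then $1\le H(\sigma)\le n$, and $H(\sigma)=n$ holds exactly when $\sigma$ is a proper coloring of all of $E$. Since $M$ is the direct sum of its pieces, $F_c(\sigma)\cap C$ is the closure of $\sigma^{-1}(c)\cap C$ for every piece $C$. Call $C$ \emph{finished} in $\sigma$ if
\[
 \sum_{c\in\Z_p}r\big(F_c(\sigma)\cap C\big)=|C|.
\]
This means that $\sigma$ colors all of $C$ properly. In particular, a finished piece remains finished in every extension of $\sigma$. Let $\bar\sigma$ be the restriction of $\sigma$ to the union of its finished pieces, and set
\[
 \lambda(\sigma)\coloneqq\big((F_c(\sigma))_{c\in\Z_p},\ \bar\sigma\big).
\]
Let $Q$ be the image of $\lambda$, ordered by inclusion in every coordinate. The group $G$ acts on $Q$ by shifting the indices of the flats and the colors of $\bar\sigma$. The map $\lambda$ is order-preserving and equivariant.

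We claim that this action is free. Otherwise, since $p$ is prime, some $\lambda(\sigma)$ is fixed by all of $G$. Then the flats $F_c(\sigma)$ are all equal to one flat $F$, which is nonempty because $\sigma$ is. Choose a piece $C$ with $X\coloneqq F\cap C\ne\emptyset$. The $p$ sets $\sigma^{-1}(c)\cap C$ are disjoint subsets of $X$, and each of them spans $X$. Hence $|X|\ge p\cdot r(X)$. By \eqref{eq:pieces}, $X=C$ and $|C|=p\cdot r(C)$, so $C$ is finished. But then $\bar\sigma$ is a nonempty partial coloring, which cannot be fixed by $G$. This proves the claim.

By Lemma~\ref{lem:degree}, there is a chain $\lambda(\sigma_1)<\dots<\lambda(\sigma_n)$ in $Q$. The value of $H$ increases strictly along it. To see this, suppose that $\lambda(\sigma)\le\lambda(\tau)$ and $H(\sigma)=H(\tau)$. Nested flats of equal rank coincide, so $F_c(\sigma)=F_c(\tau)$ for all $c$. The flats determine which pieces are finished. Thus $\bar\sigma\subseteq\bar\tau$ have the same domain, and $\lambda(\sigma)=\lambda(\tau)$.

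Since $H$ takes values in $[n]$, we conclude that $H(\sigma_n)=n$. Therefore $\sigma_n$ is the required coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
If $p=2$, every set is rainbow. Let $p$ be odd, and start with any proper coloring with $k$ colors. Choose $p$ of the colors, and restrict $M$ and the classes to the elements having these colors. The restriction is $p$-colorable. Add a coloop to each restricted class of odd size; all sizes remain at most $p-1$. Apply Theorem~\ref{thm:paired} and discard the added elements. The elements of each chosen color now form a rainbow independent set, and the other colors are unchanged. Repeat until every color has been chosen at least once.
\end{proof}

\section{An arbitrary number of bases}
\label{sec:general}

We now prove Theorem~\ref{thm:main}(b). There is nothing to prove if $k\le5$, so assume that $k\ge6$. By adding coloops, we may assume that every class has exactly $k-4$ elements.

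Choose an odd prime $p$ with
\begin{equation}\label{eq:prime}
 p\le k\le\frac{3p-1}{2}.
\end{equation}
For $k\le34$, one of $5,7,11,17,23$ will do. For $k\ge35$, Nagura's theorem with $x=\rounddown{5k/6}$ gives a prime with $5k/6<p<k$, and this prime satisfies \eqref{eq:prime}. Put $d\coloneqq k-p$, so that $0\le d\le(p-1)/2$, and fix two disjoint sets $A,A'\subseteq[k]$ of $d$ colors each.

Given a proper coloring with colors $[k]$ and a class $P$, let $P_A$ be the set of elements of $P$ whose colors lie outside $A$. We define the \emph{slack} of $P$ at $A$ to be $u\coloneqq p-|P_A|$. If $a$ el\-e\-ments of $P$ have colors in $A$, then $|P_A|=k-4-a$, and so
\begin{equation}\label{eq:slack}
 u=4+a-d.
\end{equation}
The slack at $A'$ is defined in the same way. The following operation, called an \emph{$A$-step}, recolors the elements whose colors lie outside $A$.

\begin{enumerate}
\item Number the $p$ colors outside $A$ by $1,\dots,p$, giving even numbers to all colors of $A'$. This is possible because $d\le(p-1)/2$. Regard the numbers as elements of $\Z_p$.
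\item Divide each set $P_A$ into groups. If $|P_A|\le p-1$, it forms one group. Otherwise, any $p-1$ of its elements form one group, and the remaining elements form singletons.
\item Restrict $M$ to the union of the groups, which is $p$-colorable, and add a coloop to each group of odd size. Apply Theorem~\ref{thm:paired} with the groups as classes, and discard the added coloops.
\end{enumerate}

The result is again a proper coloring with $k$ colors. An \emph{$A'$-step} is defined by exchanging the roles of $A$ and $A'$.

\begin{lemma}\label{lem:step}
Let $u$ be the slack of a class $P$ at $A$ before an $A$-step, and let $u'$ be its slack at $A'$ after the step.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item If $u\ge1$, then the elements of $P_A$ receive distinct colors, and $3-\rounddown{u/2}\le u'\le4$.
\item If $u\le0$, then $3\le u'\le5-u$.
\end{enumerate}
\end{lemma}

\begin{proof}
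Let $a'$ be the number of elements of $P$ with colors in $A'$ after the step. All of them belong to $P_A$, and $u'=4+a'-d$ by \eqref{eq:slack}.

Suppose that $u\ge1$. Then $P_A$ is a single group, so its elements receive distinct colors and $a'\le d$. Together with its added coloop, if there is one, this group receives a paired set $T$ of colors. List the numbers in $[p]\setminus T$ as $c_1<\dots<c_t$; here $t$ is odd. The numbers strictly between $c_j$ and $c_{j+1}$ form a union of pairs. Hence $c_j$ and $c_{j+1}$ have opposite parity, and at most $(t+1)/2$ of the $c_j$ are even. Thus $T$ misses at most $(t+1)/2$ colors of $A'$.

If $u$ is odd, no coloop was added and $t=u$. If $u$ is even, then $t=u-1$, and discarding the coloop frees one more color. In both cases, $P_A$ misses at most $\rounddown{u/2}+1$ colors of $A'$. Therefore
\[
 d-\rounddown{u/2}-1\le a'\le d,
\]
which proves (i).

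Suppose that $u\le0$. The group of size $p-1$ uses all but one of the $p$ colors, once each. It contributes $d-1$ or $d$ to $a'$. There are $|P_A|-(p-1)=1-u$ further elements. Hence $d-1\le a'\le d+1-u$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Start with any proper coloring and alternate $A$-steps with $A'$-steps. Fix a class, and let $u_1,u_2,\dots$ be its slacks before the successive steps, measured at $A$ before an $A$-step and at $A'$ before an $A'$-step. Let $\delta_j$ be the distance of $u_j$ from the interval $[1,4]$. Lemma~\ref{lem:step} gives the following.
\begin{itemize}
\item If $1\le u_j\le4$, then $1\le u_{j+1}\le4$.
\item If $u_j\ge5$, then $u_j=4+\delta_j$ and $1-\rounddown{\delta_j/2}\le u_{j+1}\le4$. Hence $\delta_{j+1}\le\rounddown{\delta_j/2}$.
\item If $u_j\le0$, then $u_j=1-\delta_j$ and $3\le u_{j+1}\le4+\delta_j$. Hence $\delta_{j+1}\le\delta_j$, and one of the first two cases applies to $u_{j+1}$.
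\end{itemize}
In all cases, $\delta_{j+1}\le\delta_j$ and $\delta_{j+2}\le\delta_j/2$. The $\delta_j$ are integers, and $\delta_1\le k$. After $O(\log k)$ steps, therefore, every class has slack in $[1,4]$, and this remains true before each later step.

Perform one more $A$-step, followed by an $A'$-step. By Lemma~\ref{lem:step}(i), after the first of these the elements of each color outside $A$ form a rainbow set. This includes the colors of $A'$. The second step leaves the colors of $A'$ unchanged and gives the same property to all other colors. The resulting coloring is a partition into $k$ rainbow independent sets. Deleting the coloops that were added at the beginning completes the proof.
\end{proof}

\section{Applications}
\label{sec:applications}

We apply the preceding results to Rota's basis conjecture, to weighted equitability, and to colorings of two matroids.

\subsection{Rota's basis conjecture}

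\begin{proof}[Proof of Theorem~\ref{thm:rota}]
For (i), restrict $M$ to the disjoint union of the given bases, and apply Theorem~\ref{thm:main} with $\ell=n$.

For (ii) and (iii), let $s=1$ if $n$ is prime and $s=4$ otherwise. If $n\le s$, then (ii) is trivial, while the hypothesis of (iii) forces all the bases to be equal, so that any Latin square is a solution. Assume that $n>s$.

For (ii), delete any $s$ entries from each row and truncate $M$ to rank $n-s$. The shortened rows are $n$ bases of the truncation, each of size $n-s$. By Theorem~\ref{thm:main}, they can be rearranged into $n$ rainbow independent sets of size $n-s$. Use these sets as the columns. Each row is absent from exactly $s$ columns, and we put its deleted entries into those positions.

For (iii), let $C$ be a set of $s$ elements common to all the bases. Removing $C$ from each row leaves $n$ bases of $M/C$. By Theorem~\ref{thm:main}, they can be rearranged into $n$ rainbow bases of $M/C$, which we again use as the columns. The empty cells form an $s$-regular bipartite graph between rows and columns. By K\H{o}nig's edge-coloring theorem, this graph splits into $s$ perfect matchings. Fill the cells of each matching with one element of $C$, using a different element for each matching. Every row and every column receives each element of $C$ once. Thus the rows are restored and the columns are bases of $M$.
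\end{proof}

In Rota's setting, Conjecture~\ref{conj:AB} predicts a cover by $n+1$ rainbow bases. We obtain this exact value in infinitely many ranks.

\begin{corollary}
If $n+1$ is prime, then any $n$ bases of a rank-$n$ matroid can be covered by $n+1$ bases that each contain one element from every given basis.
\end{corollary}

\begin{proof}
Add a copy of one of the bases, apply Theorem~\ref{thm:rota}(i), and delete the added elements. This leaves $n+1$ rainbow independent sets. If such a set misses one of the given bases, then it has fewer than $n$ elements and can be augmented from that basis. Repeating this extends each set as required.
\end{proof}

\subsection{Simultaneous equitability}

We turn weights into classes by the ordered grouping of Shmoys and Tardos~\cite{ST}.

\begin{proof}[Proof of Theorem~\ref{thm:equitable}]
Write $\ell=\ell(k)$. For each $i$, sort the support of $w_i$ by nonincreasing weight and cut it into consecutive classes of size $\ell$, allowing the last class to be smaller. Elements outside all supports form singleton classes. Theorem~\ref{thm:main} gives a partition into rainbow bases $B_1,\dots,B_k$.

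Fix $i$, and let $a_1\ge a_2\ge\cdots$ be the values of $w_i$, followed by zeros. Then $a_1=\mu_i$. For $t\ge1$, the number $a_{t\ell+1}$ is at most the average of the $\ell$ numbers $a_{(t-1)\ell+2},\dots,a_{t\ell+1}$. Since $B_j$ is rainbow,
\[
 w_i(B_j)\le a_1+\sum_{t\ge1}a_{t\ell+1}\le\mu_i+\frac{w_i(E)-\mu_i}{\ell}.
\]
This is \eqref{eq:equitable}. If $w_i(E)/k\le\ell\mu_i$, then
\[
 \frac{w_i(E)}{\ell}-\frac{w_i(E)}{k}=\frac{k-\ell}{\ell}\cdot\frac{w_i(E)}{k}\le4\mu_i,
\]
and the last assertion follows.
\end{proof}

\subsection{Coloring two matroids}

Throughout this subsection, $M$ and $N$ are loopless matroids on the same nonempty ground set $E$.

\begin{corollary}\label{cor:partition}
Let $N$ be a partition matroid, and let $p$ be the smallest prime greater than $\chi(N)$. Then
\[
 \chi(M\cap N)\le\max\big\{\chi(M),\ \min\{p,\ \chi(N)+4\}\big\}.
\]
In particular, $\chi(M\cap N)=\chi(M)$ whenever $\chi(M)\ge\chi(N)+4$.
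\end{corollary}

\begin{proof}
A part of $N$ with capacity $b$ has at most $b\chi(N)$ elements. Split it into at most $b$ classes of size at most $\chi(N)$. Every rainbow set is then independent in $N$, and Theorem~\ref{thm:main} applies.
\end{proof}

An arbitrary second matroid can be handled at the cost of a factor of two. The proof modifies the reduction of Harvey, Kir\'aly, and Lau~\cite{HKL}, which uses parallel copies in the dual matroid.

\begin{theorem}\label{thm:two}
Let $p$ be a prime with $p\ge2\chi(N)$. Then $\chi(M\cap N)\le\max\{\chi(M),p\}$.
\end{theorem}

\begin{proof}
If $p=2$, every set is independent in $N$, so let $p$ be odd. By recoloring $p$ colors at a time, as in the proof of Theorem~\ref{thm:main}(a), it suffices to treat the case in which $M$ is $p$-colorable.

Add the same new elements as coloops to both matroids so that $|E|=pt$ for an integer $t$, and truncate $N$ so that its rank is at most $2t$. It suffices to color this new instance. Before the truncation we had $r_N(X)\ge2|X|/p$ for all $X\subseteq E$. This remains true afterwards, since $2|X|/p\le2t$. In particular, $r_N(E)=2t$, and the dual rank function satisfies
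\begin{equation}\label{eq:dual}
 r_{N^*}(X)=|X|+r_N(E\setminus X)-2t\ge\frac{p-2}{p}\,|X|\qquad\forall X\subseteq E,
\end{equation}
with equality for $X=E$.

Let $D$ be obtained from $N^*$ by replacing each element with $p-2$ parallel copies, taken disjoint from $E$. By \eqref{eq:dual} and \eqref{eq:edmonds}, $D$ is $p$-colorable. Its size is $p$ times its rank, so every proper coloring of $D$ with $p$ colors is a partition into bases.

Apply Theorem~\ref{thm:main}(a) with $k=p$ to $M\oplus D$, where each $e\in E$ forms a class together with its $p-2$ copies. Fix a color. The elements of $E$ that have a copy of this color form a basis of $N^*$, whose complement is a basis of $N$. Every element of $E$ that has this color itself lies in that complement, because its copies have other colors. Hence the elements of $E$ of each color are independent in both $M$ and $N$.
\end{proof}

Without any slack, Theorem~\ref{thm:paired} still gives two partitions that interlace.

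\begin{corollary}
Let $p$ be an odd prime, and suppose that $E$ can be partitioned into $p$ bases in each of $M$ and $N$. Then there are partitions $(B_j)_{j\in\Z_p}$ into bases of $M$ and $(D_j)_{j\in\Z_p}$ into bases of $N$ such that $B_j\subseteq D_{j-1}\cup D_j$ for all $j$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:paired} to the direct sum of disjoint copies of $M$ and $N$, with the two copies of each element forming a class. Their colors differ by $\pm1$. Let $B_j$ consist of the elements whose copy in $M$ has color $2j$, and let $D_j$ consist of those whose copy in $N$ has color $2j+1$.
\end{proof}

\section{Conclusion}

Several questions remain.
\begin{itemize}
\item Can the constant $4$ in Theorem~\ref{thm:main}(b) be replaced by $1$? This is Conjecture~\ref{conj:HKK} for composite $k$. The smallest case that we do not cover is $k=4$ with classes of size three.
\item Can the partition in Theorem~\ref{thm:main} be found in polynomial time? The reduction in Section~\ref{sec:general} uses only $O(\log k)$ applications of Theorem~\ref{thm:paired}, but our proof of that theorem is existential.
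\item Can Theorem~\ref{thm:equitable} be given a matching lower bound, as asked in~\cite{ALRV,BLRT}? Our argument allows many classes from the same weight function to miss the same basis.
\item Is there an absolute constant $C$ such that $\chi(M\cap N)=\chi(M)$ for all matroids with $\chi(M)\ge\chi(N)+C$?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AB} R.~Aharoni and E.~Berger. The intersection of a matroid and a simplicial complex. \emph{Trans. Amer. Math. Soc.}, 358:4895--4917, 2006.

\bibitem{ABZ} R.~Aharoni, E.~Berger, and R.~Ziv. The edge covering number of the intersection of two matroids. \emph{Discrete Math.}, 312:81--85, 2012.

\bibitem{ALRV} H.~Akrami, S.~Liu, R.~Raj, and L.~A. V\'egh. Matroids are equitable. 2026.

\bibitem{AMPSZ} S.~Arndt, B.~Moseley, K.~Pruhs, C.~Swamy, and M.~Zlatin. Approximation algorithms for matroid-intersection coloring with applications to Rota's basis conjecture. arXiv:2604.03735, 2026.

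\bibitem{BKM} I.~B\'ar\'any, G.~Kalai, and R.~Meshulam. A Tverberg type theorem for matroids. arXiv:1607.01599, 2016.

\bibitem{BLRT} K.~B\'erczi, S.~Liu, V.~Reis, and J.~Tarnawski. Weighted equitability and matroid-constrained discrepancy. arXiv:2608.13983, 2026.

\bibitem{BS} K.~B\'erczi and T.~Schwarcz. Complexity of packing common bases in matroids. \emph{Math. Program.}, 188:1--18, 2021.

\bibitem{BG} E.~Berger and H.~Guo. Coloring the intersection of two matroids. \emph{Proc. Amer. Math. Soc.}, 153:4145--4154, 2025.

\bibitem{BMZ} P.~V.~M. Blagojevi\'c, B.~Matschke, and G.~M. Ziegler. Optimal bounds for the colored Tverberg problem. \emph{J. Eur. Math. Soc.}, 17:739--754, 2015.

\bibitem{BKPS} M.~Buci\'c, M.~Kwan, A.~Pokrovskiy, and B.~Sudakov. Halfway to Rota's basis conjecture. \emph{Int. Math. Res. Not.}, 2020(21):8007--8026, 2020.

\bibitem{DM} J.~Davies and C.~McDiarmid. Disjoint common transversals and exchange structures. \emph{J. London Math. Soc. (2)}, 14:55--62, 1976.

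\bibitem{Dold} A.~Dold. Simple proofs of some Borsuk--Ulam results. \emph{Contemp. Math.}, 19:65--69, 1983.

\bibitem{Drisko} A.~A. Drisko. On the number of even and odd Latin squares of order $p+1$. \emph{Adv. Math.}, 128:20--35, 1997.

\bibitem{Edmonds} J.~Edmonds. Minimum partition of a matroid into independent subsets. \emph{J. Res. Nat. Bur. Standards}, 69B:67--72, 1965.

\bibitem{Glynn} D.~G. Glynn. The conjectures of Alon--Tarsi and Rota in dimension prime minus one. \emph{SIAM J. Discrete Math.}, 24:394--399, 2010.

\bibitem{HKL} N.~J.~A. Harvey, T.~Kir\'aly, and L.~C. Lau. On disjoint common bases in two matroids. \emph{SIAM J. Discrete Math.}, 25:1792--1803, 2011.

\bibitem{HKK} F.~H\"orsch, T.~Kaiser, and M.~Kriesell. Rainbow bases in matroids. \emph{SIAM J. Discrete Math.}, 38, 2024. arXiv:2206.10322.

\bibitem{HR} R.~Huang and G.-C. Rota. On the relations of various conjectures on Latin squares and straightening coefficients. \emph{Discrete Math.}, 128:225--236, 1994.

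\bibitem{KP} R.~N. Karasev and F.~V. Petrov. Partitions of nonzero elements of a finite field into pairs. \emph{Israel J. Math.}, 192:143--156, 2012.

\bibitem{MS} R.~Montgomery and L.~Sauermann. Asymptotically-tight packing and covering with transversal bases in Rota's basis conjecture. arXiv:2508.05601, 2025.

\bibitem{Nagura} J.~Nagura. On the interval containing at least one prime number. \emph{Proc. Japan Acad.}, 28:177--181, 1952.

\bibitem{Patak} P.~Pat\'ak. Tverberg type theorems for matroids. arXiv:1702.08170, 2017.

\bibitem{Pok} A.~Pokrovskiy. Rota's basis conjecture holds asymptotically. arXiv:2008.06045, 2020.

\bibitem{ST} D.~B. Shmoys and \'E.~Tardos. An approximation algorithm for the generalized assignment problem. \emph{Math. Program.}, 62:461--474, 1993.

\bibitem{VZ} S.~T. Vre\'cica and R.~T. \v{Z}ivaljevi\'c. Chessboard complexes indomitable. \emph{J. Combin. Theory Ser. A}, 118:2157--2166, 2011.

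\bibitem{Ziegler} G.~M. Ziegler. \emph{Lectures on Polytopes}. Springer, 1995.

\bibitem{charp} Rota's basis conjecture in dimension and characteristic $p$. Preprint, arXiv:2612.11136, 2026.

\end{thebibliography}

\end{document}
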